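\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{{\bf G}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\mx}{{\mathcal X}}
\newcommand{\ri}{{\mathcal O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\nd}{\noindent}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[The Larsen--Lubotzky conjecture]
{The Larsen--Lubotzky conjecture in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

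\begin{document}

\begin{abstract}
We show that the degree of representation growth of a higher rank lattice
with finite congruence kernel, in large positive characteristic, depends
only on the absolute root system. It is a rational number given by a
geometric formula, and it is the same as in characteristic zero.
For each root system, this proves the conjecture of Larsen and Lubotzky in
all but finitely many positive characteristics. The result is
unconditional except for uniform lattices of type $A$, where the
congruence subgroup property is assumed. The proof compares numbers of
representations with volumes of definable sets, which are computed from a
single variety over $\Q$.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to determine the rate of representation
growth of arithmetic groups over function fields, by tying it to a
geometric object that does not depend on the field.

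Let $\Gamma$ be a group. Its {\it representation zeta function} is
$\zeta_\Gamma(s)=\sum_\rho(\dim\rho)^{-s}$, where $\rho$ runs over the
classes of irreducible finite-dimensional complex representations
(continuous ones, if $\Gamma$ is profinite). The abscissa of convergence
$\alpha(\Gamma)$ of this series is the degree of representation growth.
Larsen and Lubotzky \cite{LL} conjectured that {\it any two irreducible
lattices in the same higher rank semisimple group have the same abscissa}.
The conjecture is a quantitative companion to Serre's conjecture on the
congruence subgroup problem (see \cite{LM}), and it is usually studied for
lattices with finite congruence kernel.

In characteristic zero, the abscissa of such a lattice is rational by a
theorem of Avni \cite{Av}, and Avni, Klopsch, Onn and Voll \cite{AKOV}
proved that it depends only on the absolute root system. Both results rest
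on the Kirillov orbit method for $p$-adic analytic groups, as used by
Jaikin-Zapirain \cite{Ja}. That method does not apply to groups such as
${\bf SL}_n(\F_p[[t]])$, however large $p$ is. To our knowledge, the
conjecture has been established in positive characteristic only in type
$A_1$ (see \cite{LL}), and in type $A_2$ for $p>3$, by Onn, Prasad and
Singla \cite{OPS}. In both cases the local zeta functions are computed
explicitly. For a general group, Hadas \cite{Ha} showed that the groups of
points over $\Z/p^k$ and over $\F_p[t]/t^k$ have the same character
degrees, but his lower bound on $p$ depends on $k$.

Our approach comes from the work of J.~Gordon \cite{Go} on characters of
depth-zero representations. She writes a count arising in representation
theory as a sum of volumes of definable sets. Motivic integration
\cite{DL} expresses each volume through the action of Frobenius on one
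geometric object, in zero and in positive characteristic alike. Every term
of the sum excludes finitely many primes, and the last step is to show
that a fixed finite set of terms suffices for all fields.

Here we follow this plan for the representation zeta function, and obtain
the conjecture for every root system $\Phi$ in all characteristics
$p>p_0(\Phi)$. We also obtain a formula for the abscissa. The bound
$p_0(\Phi)$ is not explicit, and we prove nothing about the smaller
primes. For uniform lattices of type $A$, and only for those, finiteness
of the congruence kernel is a hypothesis.

\section{The statement}

\subsection{Notation and assumptions}
We fix a reduced irreducible root system $\Phi$ of rank $\ell$ and Coxeter
number $h$. Let $\G_0$ be the split simply connected group scheme over
$\Z$ of type $\Phi$, let $\g_0$ be its Lie algebra, and let
$n=\ell(h+1)$ be its relative dimension.

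Global fields are denoted by $F$, and nonarchimedean local fields by $E$.
The field $E$ has ring of integers $\ri$, uniformizer $\varpi$, and
residue field $\F_q$ of characteristic $p$. We always assume that $p$ is
{\it large}, that is, greater than a bound $p_0(\Phi)$ which will be
increased finitely many times. In particular, $p>3$ and the Killing form
of $\g_0$ is nondegenerate modulo $p$.

The variable $s$ is real and positive. We write $A\ll B$ if $A\le CB$, and
$A\asymp B$ if $A\ll B\ll A$. Unless we say otherwise, $C$ depends only on
$\Phi$ and $s$.

\subsection{The lattices}\label{lattices}
Let $H=\prod_{i=1}^r\G_i(E_i)$, where the $E_i$ are local fields of
characteristic $p$, the $\G_i$ are connected isotropic absolutely almost
simple groups of type $\Phi$, and $\sum_i\rk_{E_i}\G_i\ge2$. (The
existence of an irreducible lattice forces the factors to have the same
type.) Let $\Gamma$ be an irreducible lattice in $H$.

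By the arithmeticity theorem \cite{Ma}, \cite{Ve}, there are a global
field $F$ of characteristic $p$, a finite nonempty set of places $S$, and
an $F$-form $\G$ of $\G_0$, such that $\Gamma$ and $\G(\ri_{F,S})$ have
isomorphic subgroups of finite index. The {\it congruence kernel} of
$\Gamma$ is the kernel of the map from the profinite completion of
$\G(\ri_{F,S})$ to $\G(\A^S)$, where $\A^S$ is the ring of ad\`eles away
from $S$. We collect two known facts in a lemma.

\begin{lem}\label{csp}
{\bf 1.} If the congruence kernel is finite, then
$\alpha(\Gamma)=\alpha(K)$ for every compact open subgroup $K$ of
$\G(\A^S)$.

{\bf 2.} The congruence kernel is finite if $\Phi$ is not of type $A$, and
also if $\Gamma$ is not uniform.
\end{lem}\nd
{\bf Proof.} The finite-dimensional complex representations of
$\G(\ri_{F,S})$ have finite image \cite[Chapter VIII]{Ma}. By strong
approximation \cite{Pr}, its closure in $\G(\A^S)$ is open. If the
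congruence kernel is finite, the profinite completion and $K$ therefore
have isomorphic open subgroups. The abscissa is unchanged on passing to a
subgroup of finite index \cite{LM}, which gives the first statement.

In both cases of the second statement $\G$ is isotropic over $F$: an
anisotropic group is of type $A$ \cite{Har}, and gives uniform lattices.
For isotropic groups of $S$-rank at least $2$ the congruence kernel is
central and finite; see \cite{Ra}, \cite{PR}. \qed

\subsection{The main theorem}
For $k,e\ge1$, let $V_{k,e}$ be the scheme of elements $Y$ of the
$nk$-dimensional Lie algebra $\g_0[t]/t^k$ such that $\ad Y$ has rank
$2e$. If $V_{k,e}(\C)$ is nonempty, put
$d(k,e)=\dim V_{k,e}(\C)-2e$. This is the number of parameters on which
the adjoint orbits of dimension $2e$ depend. Define
\begin{equation}\label{alpha}
\alpha_\Phi=\sup_{k,e}\frac{1+d(k,e)}{e}.
\end{equation}

\begin{thm}\label{main}
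The supremum in (\ref{alpha}) is attained, so that $\alpha_\Phi$ is
rational. There exists $p_0(\Phi)$ with the following property. If $F$ is
a global field of characteristic $p>p_0(\Phi)$, $S$ is a finite set of
places, $\G$ is any $F$-form of $\G_0$, and $K$ is a compact open subgroup
of $\G(\A^S)$, then
$$
\alpha(K)=\alpha_\Phi.
$$
\end{thm}

Together with Lemma \ref{csp}, this gives the result announced in the
introduction.

\begin{cor}\label{conj}
Let $H$ be as in Section \ref{lattices}, with $p>p_0(\Phi)$. If $\Phi$ is
not of type $A$, then every irreducible lattice in $H$ has abscissa
$\alpha_\Phi$. In type $A$, the same is true of all non-uniform
irreducible lattices, and of all uniform ones with finite congruence
kernel.
\end{cor}

The proof also identifies the constant found in \cite{AKOV}.

\begin{cor}\label{zero}
Let $\G$ be a form of $\G_0$ over a number field $F$, and let $S$ be a
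finite set of places containing the archimedean ones. If $\G(\ri_{F,S})$
is infinite and has finite congruence kernel, then its abscissa is the
number (\ref{alpha}).
\end{cor}

\subsection{Remarks}
{\bf 1.} In type $A_1$ one has $d(k,e)=e$ for $e\le k$. So (\ref{alpha})
gives $2$, in agreement with \cite{LL}.

{\bf 2.} Over a number field, almost all places have large residue
characteristic. Over a function field, $p$ is the same at all places,
while the level of a representation is unbounded. So a comparison that
holds for $p$ large in terms of the level is not enough by itself. For
representations of large level $k$ we prove only an upper bound, which
loses a factor $q^{O(k/p)}$. This loss is affordable because the local
integrals converge strictly to the left of their Euler product. A gap of
this kind is familiar in characteristic zero \cite{dSG}, \cite{AKOV}.

{\bf 3.} The finitely many places where $\G$ is ramified or not
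quasi-split cannot be discarded, since a single Euler factor could
determine the abscissa. We include them by making the geometric object
equivariant under $\Aut(\G_0)$.

\medskip
In Section \ref{local} we compare representations with volumes over one
local field. In Section \ref{moti} we let the field vary and prove Theorem
\ref{main} and Corollary \ref{zero}. The standard facts that we use are
stated in the Appendix.

\section{The zeta function: a local calculation}\label{local}
In this section $E$ is a fixed local field, of either characteristic, and
$\cG$ is a smooth affine group scheme over $\ri$ whose generic fibre is a
form of $\G_0$. Every form has such a model, for instance a parahoric one.
If $\cG$ is reductive, it is the unramified twist of $\G_0$ in which
Frobenius acts through a pinned automorphism $\sigma$.

\subsection{The volumes}
Let $K=\cG(\ri)$, and let $K_m$ be the kernel of reduction modulo
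$\varpi^m$. The {\it level} of an irreducible representation of $K$ is the
least $k\ge0$ such that it is trivial on $K_k$. Write
$$
\zeta_K(s)=1+\sum_{k\ge1}Z_k(s),
$$
where $Z_k$ is the sum over the representations of level $k$.

Let $\g$ be the Lie algebra of $\cG$, a free $\ri$-module, and let $\g^*$
be its dual. We give $\g^*\otimes E$ the norm with unit ball $\g^*$, and
the Haar measure for which $\g^*$ has volume $1$. For
$Y\in\g^*\otimes E$, write the bilinear form $Y([\,\cdot\,,\cdot\,])$ as a
matrix in a basis of $\g$. Let $\Delta(Y)$ be the largest absolute value
of a minor of this matrix, the empty minor $1$ included. By the theory of
elementary divisors,
\begin{equation}\label{index}
\Delta(Y)=\bigl[\,\g:\{Z\in\g\mid Y([Z,\g])\subset\ri\}\,\bigr].
\end{equation}
In particular, $\Delta(Y)$ depends only on $Y$ modulo $\g^*$. We have
\begin{equation}\label{easy}
\Delta(\varpi^jY)\ge q^{-jn}\Delta(Y)\quad(j\ge0),\qquad
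\Delta(Y)\ge\kappa\|Y\|,
\end{equation}
where $\kappa>0$ depends on $\cG$. The second inequality holds because
$\g\otimes E$ is perfect. If $\cG$ is reductive, then $[\g,\g]=\g$, and we
take $\kappa=1$. Put
$$
I_k(s)=\int_{\|Y\|=q^k}\Delta(Y)^{-1-s/2}\,dY,\qquad
I(s)=1+\sum_{k\ge1}I_k(s).
$$
Thus $I(s)$ is the integral of $\Delta^{-1-s/2}$ over $\g^*\otimes E$. It
is a weighted sum of volumes of sets defined by conditions on the
valuations of polynomials.

We shall pass from orbits to volumes through the following identity. If a
finite group acts on a finite set, and $\Omega(Y)$ is the orbit of $Y$,
then
\begin{equation}\label{count}
\sum_{\Omega}|\Omega|^{-s/2}=\sum_Y|\Omega(Y)|^{-1-s/2}.
\end{equation}
It was used in this way for $p$-adic analytic groups in \cite{Ja}.

\subsection{Representations of large level}
\begin{prop}\label{high}
For every $k\ge2$,
$$
Z_k(s)\le\frac{|\cG(\F_q)|}{q^n}\;q^{(2+s)n\lceil k/p\rceil}\;I_k(s).
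$$
\end{prop}\nd
{\bf Proof.} Let $m=\lceil k/p\rceil$, so that $1\le m<k\le mp$. We first
show that $K_m/K_k$ is the group attached, as in Section \ref{orbit}, to
the Lie ring $\fn=\varpi^m\g/\varpi^k\g$.

Choose a closed embedding $\cG\subset{\bf GL}_d$ over $\ri$. Products of
$p$ elements vanish in the ring $\varpi^mM_d(\ri)/\varpi^kM_d(\ri)$, which
contains $\fn$. So $\exp$ is defined and injective on this ring, and the
Campbell--Hausdorff formula holds. Let $Z\in\g$, with invariant derivation
$\partial_Z$. By the Leibniz rule,
$$
f\mapsto\sum_{j<p}\frac{\varpi^{mj}}{j!}(\partial_Z^jf)(1)
$$
is a ring homomorphism $\ri[\cG]\to\ri/\varpi^k$. The corresponding point
of $\cG(\ri/\varpi^k)$ is the matrix $\exp(\varpi^mZ)$. Since $\cG$ is
smooth, this point lies in $K_m/K_k$, and $|K_m/K_k|=|\fn|$. Hence
$\exp:\fn\to K_m/K_k$ is bijective, as required.

An additive character of $E$ of conductor $\ri$ identifies the dual of
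$\fn$ with $\varpi^{-k}\g^*/\varpi^{-m}\g^*$. By Section \ref{orbit} and
(\ref{index}), the orbit of $Y$ has $\Delta(\varpi^{2m}Y)$ elements. The
corresponding character $\theta$ is nontrivial on the central subgroup
$K_{k-1}/K_k$ exactly when $\|Y\|=q^k$. Each coset of $\varpi^{-m}\g^*$
has volume $q^{mn}$. So, summing over these $\theta$ and using
(\ref{count}) and (\ref{easy}), we get
$$
\sum_\theta\theta(1)^{-s}
=q^{-mn}\int_{\|Y\|=q^k}\Delta(\varpi^{2m}Y)^{-1-s/2}\,dY
\le q^{-mn}q^{(2+s)mn}I_k(s).
$$
Every representation of $K$ of level $k$ lies over one of these $\theta$,
and has dimension at least $\theta(1)$. The number of irreducible
representations over a given $\theta$ is at most
$[K:K_m]=|\cG(\F_q)|\,q^{(m-1)n}$. \qed

\subsection{Finite reductive groups}
At bounded level we need an estimate that loses no power of $q$. For an
algebraic group $R$ over $\F_q$ with Lie algebra $\fr$, let
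$\xi_R(s)=\sum_\Omega|\Omega|^{-s/2}$, the sum being over the
$R(\F_q)$-orbits in $\fr^*(\F_q)$. The estimate for characters in the next
proof is of the same kind as those in \cite{AKOV}.

\begin{lem}\label{red}
Let $R$ be a connected reductive group over $\F_q$, with $p$ large in
terms of $\dim R$. With constants depending only on $\dim R$ and $s$:

{\bf 1.} $\zeta_{R(\F_q)}(s)\asymp\xi_R(s)$.

{\bf 2.} If $R$ is a form of $\G_0$, then
$\zeta_{R(\F_q)}(s)-1+q^{-sh/2}\asymp\xi_R(s)-1+q^{-sh/2}$.
\end{lem}\nd
{\bf Proof.} Let $T$ run over representatives of the classes of maximal
$\F_q$-tori of $R$, and let $\Sigma$ be the root system of $(R,T)$. Call
$\Psi\subset\Sigma$ {\it saturated} if $\Psi=\Sigma\cap\Q\Psi$. Put
$$
P=\sum_T\sum_\Psi q^{\dim T-\rk\Psi-s(|\Sigma|-|\Psi|)/2},
$$
where $\Psi$ runs over the saturated Frobenius-stable subsystems. Passing
to coroots preserves saturation, rank and cardinality. So $P$ is the same
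for $R$ and for its dual group $R^*$.

Each semisimple class of $R^*(\F_q)$ meets one of the dual tori
$T^*(\F_q)$, and meets each of them in a bounded number of points. By
Section \ref{finite}(a),
$$
\zeta_{R(\F_q)}(s)\asymp\sum_T\sum_{x\in T^*(\F_q)}
q^{-s(|\Sigma|-|\Psi_x|)/2},
$$
where $\Psi_x$ is the set of roots of $R^*$ that are trivial on $x$. The
number of $x$ with a given $\Psi_x$ is $\ll q^{\dim T-\rk\Psi_x}$.
Replacing $\Psi_x$ by its saturation keeps the rank and does not decrease
the summand. So the sum is $\ll P$. Conversely, a saturated stable $\Psi$
is trivial on an $\F_q$-subtorus of dimension $\dim T-\rk\Psi$, and the
points of this subtorus show that the sum is $\gg P$.

By Section \ref{finite}(d), $\xi_R(s)$ is comparable to the analogous sum
over $x\in({\rm Lie}\,T)(\F_q)$, with $\Psi_x$ the set of roots vanishing
at $x$. The same argument gives $\xi_R(s)\asymp P$. This proves the first
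statement.

For the second, let $P'$ be the part of $P$ with $\Psi\ne\Sigma$. The
subtori and subspaces attached to these $\Psi$ have positive dimension, so
we may omit their neutral elements in the lower bound. Hence both
$\zeta_{R(\F_q)}(s)-1$ and $\xi_R(s)-1$ are $\gg P'$. In the upper bound,
the $x$ with $\rk\Psi_x<\ell$ contribute $\ll P'$. The other $x$ are
bounded in number, and account for a bounded number of characters or
orbits. By Section \ref{finite}(b) and (d), each nontrivial one
contributes $\ll q^{-sh/2}$. So both sides are $\asymp P'+q^{-sh/2}$. \qed

\subsection{Groups with a unipotent radical}
Let $J\subset{\bf GL}_m$ be an algebraic group over $\F_q$, and let $U$ be
a normal unipotent $\F_q$-subgroup. Suppose that both have complexity at
most $d$, and that $p$ is large in terms of $m$ and $d$ (see Appendix,
Section \ref{complexity}). Fix a nontrivial additive character of $\F_q$.
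The orbit method attaches to $X\in\fu^*(\F_q)$ an irreducible character
$\theta_X$ of $U(\F_q)$. Put
$$
\zeta(J,U,X)=\sum_\rho(\dim\rho)^{-s},\qquad
\xi(J,U,X)=\sum_\Omega|\Omega|^{-s/2}.
$$
Here $\rho$ runs over the irreducible representations of $J(\F_q)$ lying
over $\theta_X$, and $\Omega$ runs over the $J(\F_q)$-orbits in
$\fj^*(\F_q)$ that contain an extension of $X$.

\begin{lem}\label{approx}
We have $\zeta(J,U,X)\asymp\xi(J,U,X)$, with constants depending only on
$m$, $d$ and $s$.
\end{lem}

The reduction to a reductive quotient used below appears, for
representations, in \cite{Av}, \cite{AKOV} and \cite{Ha}. We run it in
parallel with the classical reduction for coadjoint orbits, due to
Pukanszky and Duflo.

\medskip\nd
{\bf Proof.} We use induction on $\dim J-\dim U$. There are at most $m^2$
steps, so Lemma \ref{unif} applies to all the groups that occur.

{\it Step 1: passing to the stabilizer.} Let $J_X$ and $U_X$ be the
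stabilizers of $X$, and let $J'=UJ_X$. The stabilizers are smooth, so
$\fj'=\fu+\fj_X$. The group $U_X$ is connected, so by Lang's theorem
$J'(\F_q)=U(\F_q)J_X(\F_q)$. This is the stabilizer of $\theta_X$. Its
index $i$ in $J(\F_q)$ satisfies $i\asymp q^{\dim J-\dim J'}$, and
Clifford theory gives
$$
\zeta(J,U,X)=i^{-s}\zeta(J',U,X).
$$

Now let $Y\in\fj^*$ extend $X$, and let $Z\in\fu_X$. Since
$[Z,\fj]\subset\fu$, we have $Y\circ\ad Z=X\circ\ad Z$ and
$Y\circ(\ad Z)^2=0$. Therefore
\begin{equation}\label{puk}
\exp(Z)\cdot Y=Y-X\circ\ad Z.
\end{equation}
An element $W\in\fj$ is killed by all the forms $X\circ\ad Z$ exactly when
$W\cdot X$ vanishes on $\fu_X$. This means that
$W\cdot X\in\fu\cdot X$, that is, $W\in\fj'$. So these forms make up the
annihilator of $\fj'$. Consequently, $U_X(\F_q)$ acts transitively on the
rational extensions to $\fj$ of any rational form on $\fj'$ extending $X$.

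It follows that the orbits $\Omega$ counted by $\xi(J,U,X)$ are in
bijection with the orbits $\Omega'$ counted by $\xi(J',U,X)$: the part of
$\Omega$ above $U(\F_q)X$ is the full preimage of $\Omega'$. Thus
$|\Omega|=i\,q^{\dim J-\dim J'}|\Omega'|\asymp i^2|\Omega'|$, and
$$
\xi(J,U,X)\asymp i^{-s}\xi(J',U,X).
$$
So we may assume that $J=UJ_X$. Passing to the identity component, which
has bounded index, changes both sums by bounded factors. So we may also
assume that $J$ is connected. Let $V\supset U$ be its unipotent radical.

{\it Step 2: the case $V\ne U$.} Let $X'$ run over representatives of the
$J(\F_q)$-orbits in $({\rm Lie}\,V)^*(\F_q)$ that contain an extension of
$X$. By the restriction rule of Section \ref{orbit},
$$
\zeta(J,U,X)=\sum_{X'}\zeta(J,V,X'),\qquad
\xi(J,U,X)=\sum_{X'}\xi(J,V,X').
$$
The induction hypothesis applies to each term.

{\it Step 3: the case $V=U$.} Now $R=J/U=J_X/U_X$ is connected and
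reductive. By Sections \ref{cliff} and \ref{finite}(c), the invariant
character $\theta_X$ extends to $J(\F_q)$, and
$$
\zeta(J,U,X)=\theta_X(1)^{-s}\,\zeta_{R(\F_q)}(s).
$$
The extensions of $X$ to $\fj$ form an affine space with direction
$\fr^*$. The group $J_X$ acts on it, and $U_X$ acts trivially by
(\ref{puk}), because $\fj'=\fj$. There is a fixed point over $\bar\F_q$:
if $\mathfrak l$ is the Lie algebra of a Levi factor of $J_X$, then
$\fj=\mathfrak l\oplus\fu$, and we extend $X$ by zero on $\mathfrak l$.
The fixed points form a Frobenius-stable affine subspace, so one of them
is rational. Taking it as the origin, we match the orbits counted by
$\xi(J,U,X)$ with the $R(\F_q)$-orbits in $\fr^*(\F_q)$. The sizes differ
by the factor $|U(\F_q)X|=\theta_X(1)^2$. Hence
$$
\xi(J,U,X)=\theta_X(1)^{-s}\,\xi_R(s),
$$
and Lemma \ref{red} finishes the proof. \qed

\subsection{Representations of bounded level}
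\begin{prop}\label{low}
Let $k_0\ge2$, and let $p$ be large in terms of $\Phi$ and $k_0$. Suppose
that $\ri=\F_q[[t]]$ and that $\cG$ is reductive. Then, with constants
depending only on $\Phi$, $k_0$ and $s$,
$$
q^{-sh/2}+\sum_{k=1}^{k_0}Z_k(s)\asymp q^{-sh/2}+\sum_{k=1}^{k_0}I_k(s).
$$
\end{prop}\nd
{\bf Proof.} Let $J$ be the Weil restriction of $\cG$ from
$\ri/t^{k_0}$ to $\F_q$, so that $J(\F_q)=K/K_{k_0}$. Let $U$ be the
kernel of reduction modulo $t$. Fix a faithful representation over $\Z$ of
the semidirect product of $\G_0$ with its group of pinned automorphisms.
Twisting it by $\sigma$, we embed $J$ over $\F_q$ in a group ${\bf GL}_m$.
Over $\bar\F_q$ the image is conjugate to the one obtained for $\sigma=1$.
So $m$ and the complexities of $J$ and $U$ are bounded in terms of $\Phi$
and $k_0$.

The residue pairing identifies $\fj^*(\F_q)$ with $t^{-k_0}\g^*/\g^*$. A
form $Y$ vanishes on $\fu$ exactly when $\|Y\|\le q$. By Lemma \ref{unif},
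its stabilizer $J_Y$ is smooth and has a bounded number of components.
With (\ref{index}), this gives
$$
|\Omega(Y)|\asymp q^{\dim\fj-\dim\fj_Y}=\Delta(Y).
$$
By (\ref{count}), for $1\le k\le k_0$ the orbits with $\|Y\|=q^k$
contribute $\asymp I_k(s)$ to $\xi_J(s)$. Summing Lemma \ref{approx} over
the $J(\F_q)$-orbits of nonzero $X\in\fu^*(\F_q)$, we obtain
$\sum_{k=2}^{k_0}Z_k(s)\asymp\sum_{k=2}^{k_0}I_k(s)$. The second statement
of Lemma \ref{red} takes care of $k=1$. \qed

\section{Motivic interpretation}\label{moti}

\subsection{Varying the field}
Our sets are defined without quantifiers. So the geometric object that
computes their volumes can be described directly, by the method of Denef
\cite{De}; see also \cite{CT} for integrals of this shape.

Identify $\g_0$ with its dual by the Killing form. Over $\Q$, consider the
map
$$
\g_0\to\mathbb P\Bigl(\bigoplus_{j=0}^n\End(\Lambda^j\g_0)\Bigr),
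\qquad Y\mapsto(\Lambda^j\ad Y)_{0\le j\le n}.
$$
It is equivariant under $\Aut(\G_0)$, and its coordinates are the minors
that define $\Delta$. It is a closed embedding into the affine chart
$x_0\ne0$, where $x_0$ is the coordinate with $j=0$. Apply functorial
resolution of singularities \cite[Chapter 3]{Ko} to the closure of the
image and to its boundary. We obtain a smooth projective variety
$\mx\supset\g_0$ with an action of $\Aut(\G_0)$, such that the map extends
to $\mx$, and the complement of $\g_0$ is a divisor with simple normal
crossings.

Let $D_i$ be the geometric components of this divisor, and let $L$ be a
Galois number field over which they are all defined. Let $a_i\ge1$ be the
order of vanishing of $x_0$ along $D_i$. Let $b_i\in\Z$ be the order of
the pole along $D_i$ of the translation-invariant volume form on $\g_0$.
All of this, including the group action and the multiplicities $a_i$ and
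$b_i$, spreads out over $\Z[1/N]$ for some $N$. From now on $p>N$. Put
$$
c_i(s)=(1+s/2)a_i-b_i+1,\qquad c(s)=\min_ic_i(s),
$$
$$
\beta_*=2\max_i\frac{b_i-1}{a_i}-2,\qquad
\alpha_*=2\max_i\frac{b_i}{a_i}-2.
$$
The function $c$ is strictly increasing, with $c(\beta_*)=0$ and
$c(\alpha_*)=1$. In particular,
\begin{equation}\label{gap}
\beta_*<\alpha_*.
\end{equation}
We call a reductive $\cG$ {\it completely split} if $\sigma=1$ and $\F_q$
contains a residue field of $L$.

\begin{lem}\label{denef}
We have $\beta_*\ge2/h$. For $s>\beta_*$, and for $E$ and $\cG$ as in
Section \ref{local}, the following statements hold.

{\bf 1.} The integral $I(s)$ is finite.

{\bf 2.} If $\cG$ is reductive, then $I(s)-1\ll q^{-c(s)}$.

{\bf 3.} If $\cG$ is completely split, then $I(s)-1\gg q^{-c(s)}$.
\end{lem}\nd
{\bf Proof. 1.} The generic fibre of $\cG$ is the twist of $\G_0$ by a
Galois cocycle with values in $\Aut(\G_0)$. Twisting $\mx$ by the same
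cocycle gives a smooth projective compactification $\mx'$ of
$\g^*\otimes E$. Let $x\in\mx'(E)$. The Galois group permutes the boundary
components through $x$, preserving $a_i$ and $b_i$. From each orbit $o$
choose one component, with separable field of definition $E_o$ and local
equation $z_o$ over $E_o$. The conjugates of the $z_o$ have independent
differentials at $x$. So the $z_o$, together with some further functions,
identify a neighbourhood of $x$ with a neighbourhood of $0$ in
$\prod_oE_o\times E^{n-m}$, where $m$ is the number of components through
$x$. Up to factors bounded above and below near $x$,
\begin{equation}\label{chart}
\Delta(Y)^{-1-s/2}\,dY=\prod_o|z_o|_{E_o}^{c_o(s)-1}\,dz.
\end{equation}
This is integrable because all $c_o(s)$ are positive. Since $\mx'(E)$ is
compact, $I(s)$ is finite.

{\bf 2.} In this case we twist $\mx$ by $\sigma$ over $\ri$. The extensions
$E_o$ are unramified. For $x\in\mx'(\F_q)$, the same construction
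identifies the set of points reducing to $x$ with
$\prod_o\varpi\ri_{E_o}\times(\varpi\ri)^{n-m}$, and (\ref{chart}) holds
there exactly. Integrating, we get
\begin{equation}\label{formula}
I(s)=q^{-n}\sum_{x\in\mx'(\F_q)}\ \prod_o
\frac{q^{|o|}-1}{q^{|o|c_o(s)}-1},
\end{equation}
where $o$ runs over the Frobenius orbits of components through $x$. The
points outside the boundary contribute $1$. The pinned automorphisms act
linearly in some projective embedding of $\mx$, so the twisted strata have
bounded degree. Hence there are $\ll q^{n-m}$ points on exactly $m$
components. They contribute $\ll q^{-mc(s)}$ to (\ref{formula}).

{\bf 3.} Choose $i$ with $c_i(s)=c(s)$. The reduction of $D_i$ is defined
over $\F_q$. By the Lang--Weil estimate, it has $\gg q^{n-1}$ points that
lie on no other component. They contribute $\gg q^{-c(s)}$.

Finally, take $\cG=\G_0$. The rank of $\ad Y$ is at most $n-\ell=\ell h$,
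so $\Delta(Y)\le q^{\ell h}$ when $\|Y\|=q$. Hence
$I_1(s)\gg q^{\ell(1-sh/2)}$. Comparing this with the second statement as
$q\to\infty$, we see that every positive $s>\beta_*$ exceeds $2/h$. So
$\beta_*\ge2/h$. \qed

\subsection{Preparation: finitely many levels suffice}
Proposition \ref{low} excludes more and more primes as $k_0$ grows. We now
use the gap (\ref{gap}) to choose one $k_0$ for all fields. Fix numbers
$s_0$, $s_1$ with $\beta_*<s_1<s_0<\alpha_*$, and put
$$
\delta=\frac{s_0-s_1}{4},\qquad B=(2+s_0)n.
$$
Fix an integer $k_0\ge2$ with $\delta k_0\ge B+2$. These choices depend
only on $\Phi$. Increase $p_0(\Phi)$ so that $p\ge B/\delta$, and so that
Proposition \ref{low} holds for this $k_0$.

\begin{lem}\label{tail}
Let $s\ge s_0$. Then $\zeta_K(s)$ is finite for all $E$ and $\cG$ as in
Section \ref{local}. If $\cG$ is reductive, then
$$
\sum_{k>k_0}\bigl(Z_k(s)+I_k(s)\bigr)\ll q^{-2}.
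$$
\end{lem}\nd
{\bf Proof.} All the terms decrease with $s$, so we may take $s=s_0$. By
(\ref{easy}),
$$
I_k(s_0)\le(\kappa q^k)^{-2\delta}\,I(s_1).
$$
Since $B\lceil k/p\rceil\le B+\delta k$, Proposition \ref{high} gives, for
$k\ge2$,
$$
Z_k(s_0)+I_k(s_0)\le C\,q^{B-\delta k},\qquad
C=\Bigl(1+\frac{|\cG(\F_q)|}{q^n}\Bigr)\kappa^{-2\delta}I(s_1).
$$
By Lemma \ref{denef}, $C$ is always finite, and it is bounded in terms of
$\Phi$ when $\cG$ is reductive. Both assertions follow by summing a
geometric series. \qed

\medskip
Let $\eta=\min(1,s_0h/2-1)$. This is positive, because
$s_0>\beta_*\ge2/h$. Combining Lemma \ref{tail} with Proposition
\ref{low}, we find that for every reductive $\cG$ over $\F_q[[t]]$ and
every $s\ge s_0$,
\begin{equation}\label{compare}
\zeta_K(s)-1+q^{-1-\eta}\asymp I(s)-1+q^{-1-\eta}.
\end{equation}

\subsection{Proof of Theorem \ref{main}}\label{pf}
We first show that $\alpha_\Phi=\alpha_*$. Take $\cG=\G_0$ over
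$\F_q[[t]]$. The Killing form and multiplication by $t^k$ identify
$t^{-k}\g^*/\g^*$ with $\g_0\otimes\F_q[t]/t^k$. By (\ref{index}),
$\log_q\Delta(Y)$ becomes the rank of $\ad Y$. This rank is even, being
the rank of an alternating form. So
\begin{equation}\label{jets}
\sum_{j=1}^kI_j(s)=\sum_{e\ge1}|V_{k,e}(\F_q)|\,q^{-2e-es}.
\end{equation}
Fix $k$. Choose an auxiliary large prime modulo which the finitely many
schemes $V_{k,e}$ have the same dimensions as over $\C$, and let $q$ tend
to infinity through its powers with sufficiently divisible exponents. By
the Lang--Weil estimate, the right side of (\ref{jets}) has the order of
magnitude of $\max_eq^{d(k,e)-es}$.

At $s=\alpha_*$ the left side is $\ll q^{-1}$, by Lemma \ref{denef}. Hence
$1+d(k,e)\le e\alpha_*$ for all $k$ and $e$. For $k=k_0$ the left side is
also $\gg q^{-1}$, by Lemmas \ref{denef} and \ref{tail}. So equality holds
for some $e$. This shows that the supremum in (\ref{alpha}) is attained
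and equals $\alpha_*$.

Now let $F$, $S$ and $\G$ be as in the theorem. Spread $\G$ out to a
reductive group scheme away from finitely many places, and choose smooth
affine models at the remaining places. Denote the resulting model over
$\ri_v$ by $\cG_v$, and the cardinality of the residue field by $q_v$. All
compact open subgroups of $\G(\A^S)$ are commensurable, so we may assume
that $K=\prod_{v\notin S}\cG_v(\ri_v)$. Then
$$
\zeta_K(s)=\prod_{v\notin S}\zeta_v(s),\qquad
\zeta_v=\zeta_{\cG_v(\ri_v)}.
$$
Let $s\ge s_0$. By Lemma \ref{tail}, every factor is finite. So the
product converges if and only if $\sum_v(\zeta_v(s)-1)$ does, where we may
restrict the sum to the places with $\cG_v$ reductive. Recall that
$\sum_vq_v^{-u}$ converges for $u>1$.

If $s>\alpha_*$, then $c(s)>1$. By (\ref{compare}) and Lemma \ref{denef},
$$
\zeta_v(s)-1\ll q_v^{-c(s)}+q_v^{-1-\eta},
$$
and the product converges.

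Let $F'$ be a finite Galois extension of $F$ that splits $\G$ and contains
a residue field of $L$ of characteristic $p$. For almost all $v$ that
split completely in $F'$, the model $\cG_v$ is completely split. For these
$v$, (\ref{compare}) and Lemma \ref{denef} give
$$
\zeta_v(\alpha_*)-1+q_v^{-1-\eta}\gg q_v^{-1}.
$$
These places have positive Dirichlet density, by Chebotarev's theorem, so
the sum of $q_v^{-1}$ over them diverges. Thus
$\zeta_K(\alpha_*)=\infty$, and $\alpha(K)=\alpha_*=\alpha_\Phi$. \qed

\subsection{Proof of Corollary \ref{zero}}
By \cite[Theorem 1.1]{AKOV}, all the groups in the corollary have the same
abscissa. So it is enough to treat $\Gamma=\G_0(\Z[1/M])$, where $M$ is
the product of all primes up to a large bound. This group has finite
congruence kernel.

The theorem of Hadas \cite{Ha} says that, for a smooth affine group scheme
over $\Z$ and a fixed $k$, the groups of points over $\Z/p^k$ and
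$\F_p[t]/t^k$ have isomorphic complex group algebras for all large $p$.
We apply it to $\G_0$ and $k_0$, and apply Lemma \ref{tail} over both
$\Q_p$ and $\F_p((t))$. For $p\nmid M$ and $s\ge s_0$, this gives
$$
\bigl|\zeta_{\G_0(\Z_p)}(s)-\zeta_{\G_0(\F_p[[t]])}(s)\bigr|\ll p^{-2}.
$$
The argument of Section \ref{pf}, with the primes that split completely in
$L$, now shows that $\prod_{p\nmid M}\zeta_{\G_0(\Z_p)}(s)$ has abscissa
$\alpha_\Phi$. By \cite{LL}, up to passage to subgroups of finite index,
$\zeta_\Gamma$ is this product times the zeta function of the algebraic
representations of $\G_0(\C)$, and the latter has abscissa $2/h$. Since
$2/h\le\beta_*<\alpha_\Phi$, we get $\alpha(\Gamma)=\alpha_\Phi$. \qed

\section{Appendix: Background results}

\subsection{The orbit method}\label{orbit}
We refer to \cite{Ka}, \cite{BS}. Let $\fn$ be a Lie ring of $p$-power
order and nilpotency class less than $p$. The Campbell--Hausdorff formula
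makes it into a group $\exp\fn$. The irreducible characters of this group
are in bijection with its orbits $\Omega$ on the Pontryagin dual of $\fn$,
by the formula
$$
\theta_\Omega(\exp Z)=|\Omega|^{-1/2}\sum_{Y\in\Omega}Y(Z).
$$
In particular, $\theta_\Omega(1)=|\Omega|^{1/2}$. The stabilizer of $Y$ is
$\exp\{Z\mid Y([Z,\fn])=1\}$. The formula shows that the bijection
commutes with automorphisms. It also gives the {\it restriction rule}: the
constituents of the restriction of $\theta_\Omega$ to the group of an
ideal correspond to the orbits contained in the restriction of $\Omega$ to
that ideal.

\subsection{Clifford theory}\label{cliff}
We refer to \cite[Chapters 6 and 11]{Is}. Let $A'$ be a normal subgroup of
a finite group $A$, and let $\theta$ be an irreducible character of $A'$.
Induction from the stabilizer of $\theta$ to $A$ is a bijection between
the sets of irreducible characters lying over $\theta$. Suppose that
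$\theta$ is invariant. The obstruction to extending it to $A$ lies in
$H^2(A/A',\C^*)$, and has $p$-power order if $A'$ is a $p$-group. If an
extension exists, multiplication by it is a bijection from the irreducible
characters of $A/A'$ to those of $A$ lying over $\theta$.

\subsection{Groups of bounded complexity}\label{complexity}
We say that a reduced closed subgroup of ${\bf GL}_m$ has {\it complexity
at most $d$} if, over the algebraic closure, it is the zero set of
polynomials of degree at most $d$ in the matrix entries. The next lemma is
a standard consequence of spreading out.

\begin{lem}\label{unif}
Given $m$ and $d$, there is $d'\ge2m$ with the following property. Let
$U\subset J\subset{\bf GL}_m$ be groups of complexity at most $d$ over an
algebraically closed field of characteristic $p>d'$. Suppose that $U$ is
normal in $J$ (possibly $U=J$), and let $X\in\fu^*$. Then:

{\bf 1.} The scheme-theoretic stabilizers $J_X$ and $U_X$ are smooth.

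{\bf 2.} The groups $J$, $J^\circ$, $J_X$, $U_X$, $UJ_X$ and the unipotent
radical of $J^\circ$ have complexity at most $d'$, and at most $d'$
components.

{\bf 3.} The group scheme $J^\circ$ is the semidirect product of a
reductive group and its unipotent radical.

{\bf 4.} If $U$ is unipotent, then it is connected, and the matrix
exponential is an isomorphism of varieties $\fu\to U$.
\end{lem}\nd
{\bf Proof.} Suppose that there is a counterexample for every $d'$. Extend
each $X$ to a linear form on all matrices. Each counterexample is then
given by a bounded number of coefficients. An ultraproduct of them is a
triple $(J,U,X)$ over an algebraically closed field of characteristic
zero, where the four assertions hold for some value of $d'$. They involve
finitely many schemes and morphisms. So they continue to hold in all
geometric fibres of a model over a finitely generated subring. The
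inclusion of this ring in the ultraproduct comes from homomorphisms to
almost all of the original fields, and almost all of the resulting fibres
are the given counterexamples. This is a contradiction. \qed

\medskip
We also use that a connected linear algebraic group $J$ over $\F_q$
satisfies $(q-1)^{\dim J}\le|J(\F_q)|\le(q+1)^{\dim J}$.

\subsection{Reductive groups over finite fields}\label{finite}
Let $R$ be a connected reductive group over $\F_q$, with $p$ large in
terms of $\dim R$. All bounds below depend only on $\dim R$.

(a) The irreducible characters of $R(\F_q)$ are partitioned into Lusztig
series, indexed by the semisimple classes of the dual group $R^*(\F_q)$.
The series of $x$ is in bijection with the set of unipotent characters of
the centralizer $C$ of $x$ in $R^*(\F_q)$, and the bijection multiplies
degrees by $[R^*(\F_q):C]_{p'}$ \cite[Chapter 13]{DM}. So each series has
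bounded size, and its smallest degree is this index.

(b) If $R$ is a form of $\G_0$, then every nontrivial irreducible
character of $R(\F_q)$ has degree $\gg q^{h^\vee-1}$, where $h^\vee$ is
the dual Coxeter number; see the table in \cite{LS}. For every $\Phi$ one
has $h^\vee-1\ge h/2$.

(c) The group $H^2(R(\F_q),\C^*)$ has order prime to $p$. Indeed, let
$R^{sc}$ be the simply connected cover of the derived group. The map
$R^{sc}(\F_q)\to R(\F_q)$ has kernel and cokernel of order prime to $p$,
and for $p>3$ the group $R^{sc}(\F_q)$ has trivial Schur multiplier
\cite{St}.

(d) The adjoint and coadjoint representations of $R$ are isomorphic over
$\F_q$. The number of $R(\F_q)$-orbits in $\fr(\F_q)$ with semisimple part
in a given orbit is bounded, and the semisimple orbit is the smallest of
them. Every semisimple orbit meets $({\rm Lie}\,T)(\F_q)$ for some maximal
$\F_q$-torus $T$, and meets each such set in a bounded number of points.
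The orbit of $x\in({\rm Lie}\,T)(\F_q)$ has size $\asymp q^r$, where $r$
is the number of roots not vanishing at $x$. If $R$ is a form of $\G_0$,
then a nonzero nilpotent orbit has dimension at least $2h^\vee-2\ge h$,
and so each rational orbit in it has size $\gg q^h$. See \cite{SS},
\cite{Ca}.

\end{document}
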